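# A universal Tracy–Widom approximation for the longest increasing subsequence of an i.i.d. sample

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L_n$ be the length of the longest strictly increasing subsequence of $n$ i.i.d. real random variables. For discrete laws, Basdevant, Gerin and Marivain determined $L_n$ up to a factor of 2. They conjectured that $L_n\sim f_n$ for an explicit variational quantity $f_n$, and left the fluctuations open. We prove that, for every law and every $n$, the distribution of $L_n$ is approximated by that of $f_n+\sigma_n\chi$, where $\sigma_n$ is explicit and $\chi$ has the GUE Tracy–Widom law. The error bound has the optimal order $1/(1+\sigma_n)$, decays exponentially in the tails, and involves only absolute constants. This proves the conjecture, gives the mean and the standard deviation of $L_n$ up to a universal additive constant, and shows exactly when the fluctuations are Tracy–Widom.

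## 1. Introduction

Let $X_1,X_2,\dots$ be i.i.d. with an arbitrary law $\rho$ on $\mathbb R$. Let $L_n$ be the length of the longest strictly increasing subsequence of $X_1,\dots,X_n$. Write $(p_i)$ for the masses of the atoms of $\rho$, and put $\gamma=1-\sum_i p_i$ and $W=\rho(\{X_1\})$. For $t>0$ define
$$
f_t=\inf_{a>0}\Big\{at+\mathbb E\frac1{a+W}\Big\}=\inf_{a>0}\Big\{at+\frac\gamma a+\sum_i\frac{p_i}{a+p_i}\Big\}.
$$
Let $\chi$ have the GUE Tracy–Widom distribution function $F_2$. The letters $C,c$ denote positive absolute constants that may change from line to line.

### Previous results

*Atomless laws.* Here $L_n$ is the longest increasing subsequence of a uniform permutation, and $f_n=2\sqrt n$. The asymptotics $L_n\sim2\sqrt n$ is due to Logan–Shepp [LS] and Vershik–Kerov [VK]. Baik, Deift and Johansson [BDJ] proved that $(L_n-2\sqrt n)/n^{1/6}\to\chi$ in law and in moments. Baik and Jenkins [BJ] obtained the rate $O(n^{-1/6}\sqrt{\log n})$. Bornemann [Bo] obtained full expansions, conditionally on a tameness hypothesis.

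*Laws with atoms.* The best general results I know are those of Basdevant, Gerin and Marivain [BGM]. For discrete $\rho$ they prove that, almost surely,
$$
\liminf L_n/w_n\ge1,\qquad \limsup L_n/f_n\le 1 .
$$
Here $w_n\in[f_n/2,f_n]$ solves $w=\sum_i np_i/(np_i+w)$. They conjecture that $L_n/f_n\to1$ almost surely [BGM, Conjecture 1.3], and prove this when $\limsup p_{i+1}/p_i<1$. For arbitrary $\rho$ they show that $L_n/\sqrt n\to2\sqrt\gamma$ and $\operatorname{Var}L_n\le\mathbb EL_n$. They leave the order of the fluctuations open.

Exact formulas and limit theorems for words on finite alphabets appear in [TW2, ITW, J2].

### New results

Put $t_*=\mathbb EW^{-2}$, which is finite exactly when $\rho$ has finite support. For $t<t_*$, the infimum defining $f_t$ is attained at the unique $a_t>0$ with $\mathbb E(a_t+W)^{-2}=t$. Define $\sigma_t>0$ by
$$
\sigma_t^3=\mathbb E\frac{a_t^2}{(a_t+W)^3}=\frac{\gamma}{a_t}+\sum_i\frac{a_t^2\,p_i}{(a_t+p_i)^3}.
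$$
For $t\ge t_*$ put $a_t=\sigma_t=0$. In that case $f_t$ is the number of atoms. We always have $\sigma_t^3\le f_t/2$ (Lemma 6).

**Theorem 1.** There are absolute constants $C,c>0$ such that, for every law $\rho$ on $\mathbb R$, every $n\ge1$ and every $z\in\mathbb R$,
$$
\big|\mathbb P(L_n\le z)-\mathbb P(f_n+\sigma_n\chi\le z)\big|\le\frac{C}{1+\sigma_n}\exp\Big(-c\,\frac{|z-f_n|}{1+\sigma_n}\Big).\tag{1}
$$

No regularity is assumed, and $\rho$ may depend on $n$. For atomless $\rho$ we have $\sigma_n=n^{1/6}$, so (1) also removes the factor $\sqrt{\log n}$ from the rate of [BJ].

**Corollary 2 (the conjecture, with a rate).** If $\rho$ has infinite support, then $f_n\to\infty$ and almost surely
$$
\limsup_{n\to\infty}\frac{|L_n-f_n|}{(1+\sigma_n)\log f_n}\le C .
$$
In particular $L_n=f_n+O(f_n^{1/3}\log f_n)$ and $L_n/f_n\to1$ almost surely.

For finite support the conjecture is trivial, since $L_n=f_n$ eventually.

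**Corollary 3 (fluctuations).**

(a) For all $\rho$ and $n$,
$$
|\mathbb EL_n-f_n-\sigma_n\mathbb E\chi|\le C,\qquad|\operatorname{Var}L_n-\sigma_n^2\operatorname{Var}\chi|\le C(1+\sigma_n).
$$
In particular $\operatorname{Var}L_n\le C(\mathbb EL_n)^{2/3}$.

(b) Let $\rho$ be fixed or depend on $n$. If $\sigma_n\to\infty$, then $(L_n-f_n)/\sigma_n\to\chi$ in law and in all moments, and the Kolmogorov distance has exact order $1/\sigma_n$. If $\sigma_n\not\to\infty$, no affine rescaling of $L_n$ converges to a continuous law.

(c) For fixed $\rho$, the sequence $\operatorname{Var}L_n$ is bounded if and only if $\gamma=0$ and $\sup_{a>0}\#\{i:a\le p_i<2a\}<\infty$.

**Corollary 4 (examples).** Fix $\rho$. The fluctuations are Tracy–Widom in each of the following cases.

(a) $\gamma>0$. Then $\sigma_n\sim(\gamma n)^{1/6}$.

(b) There are infinitely many atoms and $p_{i+1}/p_i\to1$.

(c) $\gamma=0$ and $p_i\sim b\,i^{-\beta}$ with $b>0$, $\beta>1$. Then, almost surely,
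$$
L_n\sim f_n\sim(\beta+1)\Big(\frac{\pi}{\beta^2\sin(\pi/\beta)}\Big)^{\frac\beta{\beta+1}}(bn)^{\frac1{\beta+1}},\qquad\sigma_n\sim\Big(\frac{f_n}{2\beta}\Big)^{1/3}.
$$

When $\sigma_n$ is bounded, Theorem 1 gives exponential tails for $L_n-f_n$ but does not identify a limit law. The following elementary complement covers the geometric and Poisson laws.

**Proposition 5.** Let $\rho$ live on $\{1,2,\dots\}$, with $p_i=\rho(\{i\})>0$ and $p_{i+1}/p_i\to\theta<1$.

(a) Suppose $\theta>0$ and $np_{k_n}\to\lambda\in(0,\infty)$ along a sequence $n\to\infty$. Along this sequence, $L_n-k_n$ converges to a law on $\mathbb Z$ that depends only on $(\theta,\lambda)$.

(b) Suppose $\theta=0$, and let $k_n=\max\{i:n^2p_{i-1}p_i\ge1\}$. Then $\mathbb P(L_n\in\{k_n-1,k_n\})\to1$ and $\mathbb P(L_n=k_n-1)=e^{-np_{k_n}}+o(1)$.

### Method

We start from Gessel's Toeplitz determinant and the Borodin–Okounkov identity. Gravner, Tracy and Widom [GTW] took this route for a related growth model; see also [Em] for steepest descent in inhomogeneous models. Estimating the two Hankel factors of a kernel to obtain a rate is standard, see [EK].

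The difficulty is uniformity in $\rho$, and three steps provide it.

1. The phase function is $\sigma^3$ times a convex combination of members of a one-parameter family, and the same two contours work for every member (Section 3).
2. Log-concavity of the distribution function turns two-point estimates into lower tail bounds. For bounded $\sigma$, the required estimate comes from a change of measure applied to the greedy subsequence of [BGM] (Section 5). Related log-concavity results appear in [BKM].
3. An anti-concentration argument removes the logarithmic loss in Johansson's monotone de-Poissonization [J1] (Section 6).

## 2. Preliminaries

Let $(N_t)$ be a rate-one Poisson process independent of the $X_i$. Put $L_0=0$ and $\Lambda_t=L_{N_t}$. We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace and Hilbert–Schmidt norms, and $\phi_k$ for the $k$-th Laurent coefficient of a function $\phi$.

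### Quoted results

**(G) Gessel's formula** [Ge, ITW]. If $\rho$ has finite support, then for $m\ge0$
$$
\mathbb P(\Lambda_t\le m)=e^{-t}D_m,\qquad D_m=\det(\phi_{i-j})_{i,j=1}^m,\qquad \phi(z)=e^{tz}\prod_i(1-p_i/z)^{-1}.
$$
Here $D_0=1$ and $\phi$ is expanded in $|z|>1$. The formula is usually stated for strictly decreasing subsequences; reversing the word gives this form.

**(BO) The Borodin–Okounkov identity** [BO, BW]. Let $V=\sum_{k\ne0}V_kz^k$ be holomorphic near a circle centred at $0$. Let $V_+$ and $V_-$ be its parts with positive and negative powers. For $m\ge1$,
$$
\det\big((e^V)_{i-j}\big)_{i,j=1}^m=\exp\Big(\sum_{k\ge1}kV_kV_{-k}\Big)\det(I-K)_{\ell^2\{m,m+1,\dots\}},
$$
where $K(i,j)=\sum_{l\ge1}(e^{V_--V_+})_{i+l}\,(e^{V_+-V_-})_{-j-l}$. The radius of the circle is immaterial, since rescaling $z$ changes no principal minor.

**(A) Airy facts** [TW1]. Let $A_x$ be the operator on $L^2(0,\infty)$ with kernel $\operatorname{Ai}(x+u+v)$. Then $0\le A_x^2\le I$ and $F_2(x)=\det(I-A_x^2)$. The density $F_2'$ is positive and continuous, and $F_2'(x)\le Ce^{-6|x|}$. The classical asymptotics of the Airy function give $|\operatorname{Ai}(x)|+|\operatorname{Ai}'(x)|\le Ce^{-x}$ on $\mathbb R$, and
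$$
\operatorname{Tr}A_x^2=\int_0^\infty u\operatorname{Ai}(x+u)^2\,du\ge c|x|^{3/2}\qquad(x\le0).
$$

### The parameters

**Lemma 6.** The function $t\mapsto f_t$ is nondecreasing, and for $t,u>0$,
$$
2\sigma_t^3\le f_t\le2\sqrt t,\qquad|\sigma_t^3-\sigma_u^3|\le|f_t-f_u|\le2|\sqrt t-\sqrt u| .
$$
If $\rho$ has infinite support, then $a_t$ decreases continuously to $0$ and $f_t\to\infty$.

*Proof.* Taking $a=t^{-1/2}$ in the infimum gives $f_t\le2\sqrt t$. Now let $t<t_*$, and write $a=a_t$ and $M_j=\mathbb E(a+W)^{-j}$. Then $aM_{j+1}\le M_j$ and $t=M_2\le a^{-2}$. Hence
$$
f_t=aM_2+M_1\ge2a^2M_3=2\sigma_t^3 .
$$
Differentiating in $t$ gives $a'=-1/(2M_3)$ and
$$
f_t'=a\le t^{-1/2},\qquad(\sigma_t^3)'=a\Big(-1+\frac{3aM_4}{2M_3}\Big)\in[-a,a/2].
$$
If $t_*<\infty$, both $f_t$ and $\sigma_t$ are continuous at $t_*$ and constant afterwards. The inequalities follow. If the support is infinite, then $t_*=\infty$, so $a_t\downarrow0$ and $f_t\ge M_1\to\mathbb EW^{-1}=\infty$. ∎

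### Reduction to finite support

It suffices to prove Theorem 1 for finitely supported laws. Indeed, let $\rho$ have infinite support and fix $n$. Let $\rho_k$ be the image of $\rho$ under the nondecreasing map
$$
\pi_k(x)=\max\big(-k,\min(k,2^{-k}\lfloor2^kx\rfloor)\big).
$$
For large $k$, the values $\pi_k(X_1),\dots,\pi_k(X_n)$ are in the same relative order as $X_1,\dots,X_n$. Also $W_k=\rho_k(\{\pi_k(X_1)\})\to W$ pointwise. Hence $\mathbb E(a+W_k)^{-j}\to\mathbb E(a+W)^{-j}$ locally uniformly in $a>0$. So the parameters $a_n,f_n,\sigma_n$ of $\rho_k$ converge to those of $\rho$, which are positive, and (1) passes to the limit for each $z$.

**In Sections 3–6, $\rho$ has finite support.**

## 3. Exact formulas and uniform contours

Fix $t>0$. Write $a,f,\sigma$ for $a_t,f_t,\sigma_t$, and $F(m)=\mathbb P(\Lambda_t\le m)$. Put $q_i=p_i/(a+p_i)$ and $r_i=1-q_i$. The definitions give, also when $a=0$,
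$$
at=\sum_iq_ir_i,\qquad f=\sum_iq_i(1+r_i),\qquad\sigma^3=\sum_iq_ir_i^2,\qquad\sum_i\frac{q_i^2}{p_i}\le t.\tag{2}
$$

**Lemma 7.** The function $\log F$ is concave on $\{0,1,2,\dots\}$. Consequently, if $m_1<m_2$ are integers and $F(m_1)\le e^{-\kappa(m_2-m_1)}F(m_2)$, then
$$
F(m)\le e^{-\kappa(m_1-m)}F(m_1)\quad\text{for all integers }m\le m_1 .
$$

*Proof.* By the Jacobi–Trudi identity, each minor of the Toeplitz matrices of $e^{tz}$ and of $\prod_i(1-p_i/z)^{-1}$ is zero or a skew Schur function at a nonnegative specialization. By Cauchy–Binet, all minors of $(\phi_{i-j})$ are therefore nonnegative. For $m\ge1$, the Desnanot–Jacobi identity gives
$$
D_{m+1}D_{m-1}=D_m^2-\det(\phi_{i-j+1})_{i,j=1}^m\det(\phi_{i-j-1})_{i,j=1}^m\le D_m^2 .
$$
Now use (G), together with $F(m)>0$ for $m\ge0$ and $F(m)=0$ for $m<0$. ∎

Assume $a>0$ for the rest of this section. Define
$$
H(w)=e^{at(w-1)}\prod_i\frac{w}{q_i+r_iw},\qquad h_k^\pm=\frac1{2\pi\mathrm i}\oint\big(H(w)w^{-k}\big)^{\pm1}\frac{dw}w ,
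$$
where the contour is a large circle. For $h_k^-$ any circle centred at $0$ may be used. Both sequences decay faster than any exponential as $k\to+\infty$.

Apply (BO) to $\phi$, with $V_+=tz$ and $V_-=-\sum_i\log(1-p_i/z)$. The prefactor is $e^t$. Under the substitution $z=-aw$, the function $e^{V_--V_+}$ becomes a constant multiple of $H(w)$. Thus $K(i,j)=(-a)^{j-i}\sum_{l\ge1}h^+_{i+l}h^-_{j+l}$. The factor $(-a)^{j-i}$ does not affect principal minors, so for $m\ge1$
$$
F(m)=\det(I-\mathsf H_m^+\mathsf H_m^-),\qquad\mathsf H_m^\pm=(h^\pm_{m+i+j+1})_{i,j\ge0}.\tag{3}
$$

On $\mathbb C\setminus(-\infty,0]$ let $\Phi(w)=\log H(w)-f\log w$, with $\Phi(1)=0$. For $k\ge1$ and any $R>0$,
$$
h_k^+=\frac1{2\pi\mathrm i}\int_{R-\mathrm i\infty}^{R+\mathrm i\infty}e^{\Phi(w)}w^{f-k}\frac{dw}w,\qquad h_k^-=\frac1{2\pi\mathrm i}\oint_{|w|=R}e^{-\Phi(w)}w^{k-f}\frac{dw}w.\tag{4}
$$
The first formula holds because $H(w)w^{-k-1}$ has all its poles in $(-\infty,0]$ and is $O(|w|^{-2})$ at infinity in $\{\operatorname{Re}w\le R\}$.

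By (2), and since $q_i+r_iw=1+r_i(w-1)$,
$$
w\Phi'(w)=\sum_iq_i\Big(r_i(w-1)+\frac1{q_i+r_iw}-1\Big)=(w-1)^2\sum_i\frac{q_ir_i^2}{q_i+r_iw}.\tag{5}
$$
The weights $q_ir_i^2$ sum to $\sigma^3$, which is why all the estimates below are uniform in $\rho$. Integrating (5) gives
$$
\Big|\Phi(w)-\frac{\sigma^3(w-1)^3}3\Big|\le C\sigma^3|w-1|^4\quad(|w-1|\le\tfrac12),\qquad|\Phi(R)|\le C\sigma^3\quad(\tfrac12\le R\le2).\tag{6}
$$

**Lemma 8.**

(a) For $0<R<1$ and $|\alpha|<\pi$,
$$
|e^{-\Phi(Re^{\mathrm i\alpha})}|\le e^{-\Phi(R)}\exp\big(-2R(1-R)\sigma^3(1-\cos\alpha)\big).
$$

(b) For $R>1$ and $w=R+\mathrm iy$ with $y\in\mathbb R$,
$$
|e^{\Phi(w)}|\le e^{\Phi(R)}\,(|w|/R)^{-(1-R^{-2})\sigma^3}.
$$

*Proof.* By conjugation symmetry we may take $\alpha,y\ge0$.

(a) For $w=Re^{\mathrm i\alpha}$ we have $|q_i+r_iw|\le1-r_i(1-R)$, so $|q_i+r_iw|^{-2}-1\ge2r_i(1-R)$. The middle expression in (5) gives
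$$
\frac d{d\alpha}\operatorname{Re}\Phi=-\operatorname{Im}(w\Phi')=R\sin\alpha\sum_iq_ir_i\big(|q_i+r_iw|^{-2}-1\big)\ge2R(1-R)\sigma^3\sin\alpha .
$$
Integrate in $\alpha$.

(b) Put $u=w-1$, so that $\operatorname{Re}u>0$. For $0\le r\le1$ we have $|1+ru|\le|w|$, and
$$
\operatorname{Im}\frac{u^2}{(1+u)(1+ru)}=\frac{y\,\big(2\operatorname{Re}u+(1+r)|u|^2\big)}{|w|^2\,|1+ru|^2}\ge\frac{y(|w|^2-1)}{|w|^4}\ge(1-R^{-2})\frac y{|w|^2}.
$$
The last expression in (5) now gives
$$
\frac d{dy}\operatorname{Re}\Phi=-\operatorname{Im}\Phi'\le-(1-R^{-2})\sigma^3\frac d{dy}\log|w| .
$$
Integrate in $y$. ∎

## 4. The Poissonized estimate for large $\sigma$

Put $\omega(x)=e^{-x/2}+e^{-2x}$.

**Lemma 9.** If $\sigma\ge4$ and $k=f+\sigma x$ is an integer with $x\ge-\sigma/2$, then
$$
|\sigma h_k^\pm-\operatorname{Ai}(x)|\le C\omega(x)/\sigma .
$$

*Proof.* We have $k\ge2\sigma^3-\sigma^2/2\ge1$, so (4) applies. Write $\zeta=1+\mathrm is$ with $s\in\mathbb R$. Then
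$$
\operatorname{Ai}(x)=\frac1{2\pi}\int G(s)\,ds,\qquad G=\exp(\zeta^3/3-x\zeta).
$$
In (4), substitute $w=1+\zeta/\sigma$ for $h_k^+$ and $w=e^{-\zeta/\sigma}$ for $h_k^-$. This gives $\sigma h_k^\pm=\frac1{2\pi}\int G^\pm(s)\,ds$, where
$$
G^+=\exp\big(\Phi(1+\zeta/\sigma)-(\sigma x+1)\log(1+\zeta/\sigma)\big),
$$
$$
G^-=\exp\big(-\Phi(e^{-\zeta/\sigma})-x\zeta\big)\mathbf 1_{|s|<\pi\sigma}.
$$

We claim that $|G|$, $|G^-|$ and $|G^+|$ are all bounded by
$$
M(s)=C\max(e^{-x},e^{-3x/4})\,(1+s^2)^{-4}.
$$
First, $|G|=e^{1/3-x-s^2}$. Next, take $R=e^{-1/\sigma}$ in Lemma 8(a). Since $|\Phi(R)|\le C$ by (6), we get $|G^-|\le Ce^{-x-cs^2}$.

For $G^+$, take $R=1+1/\sigma$ in Lemma 8(b). Again $|\Phi(R)|\le C$. Also $1-R^{-2}\ge1/\sigma$, so $(1-R^{-2})\sigma^3+\sigma x+1\ge\sigma^2/2$. Therefore
$$
|G^+|\le CR^{-\sigma x}\Big(1+\frac{s^2}{(\sigma+1)^2}\Big)^{-\sigma^2/4}\le CR^{-\sigma x}\Big(1+\frac{s^2}{25}\Big)^{-4},
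$$
by Bernoulli's inequality with exponent $\sigma^2/16\ge1$. Since $\sigma\log R\in[3/4,1]$, the claim follows.

If $|\zeta|\le\sigma/3$, then by (6) the exponents of $G^\pm$ and $G$ differ by at most $C(1+|x|)|\zeta|^4/\sigma$. Using $|e^{u}-e^{v}|\le|u-v|\max(|e^u|,|e^v|)$, we obtain
$$
|G^\pm-G|\le C(1+|x|)\,|\zeta|^4M(s)/\sigma .
$$
This also holds for $|\zeta|>\sigma/3$, because $|G^\pm-G|\le2M(s)$. Integrate in $s$ and use $(1+|x|)\max(e^{-x},e^{-3x/4})\le C\omega(x)$. ∎

The next lemma gains a factor $e^{-\operatorname{Tr}Q}$, which we need in the lower tail.

**Lemma 10.** Let $Q,S$ be trace-class operators with $0\le Q\le I$ and $\|S\|_1\le1$. Then
$$
|\det(I-Q-S)-\det(I-Q)|\le2e\,\|S\|_1\,e^{-\operatorname{Tr}Q}.
$$

*Proof.* By finite-dimensional approximation we may work in dimension $d<\infty$, and we may assume $S\neq0$. Applying $s\le e^{s-1}$ to singular values gives $|\det B|\le\exp(\|B\|_1-d)$ for every matrix $B$. Since $\|I-Q\|_1=d-\operatorname{Tr}Q$, the polynomial $g(z)=\det(I-Q-zS/\|S\|_1)$ satisfies $|g(z)|\le e^{1-\operatorname{Tr}Q}$ for $|z|\le1$. Apply Schwarz's lemma to $g(z)-g(0)$ at $z=\|S\|_1$. ∎

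**Proposition 11.** There is an absolute constant $\sigma_*\ge4$ such that, if $\sigma\ge\sigma_*$, then
$$
|\mathbb P(\Lambda_t\le f+\sigma x)-F_2(x)|\le Ce^{-|x|}/\sigma\qquad\text{for all }x\in\mathbb R .
$$

*Proof.* Put $x_0=\frac15\log\sigma$ and $m=\lfloor f+\sigma x\rfloor$.

*Case $x\ge-x_0$.* Here $m\ge1$. Embed $\ell^2\{0,1,\dots\}$ isometrically in $L^2(0,\infty)$ by $e_j\mapsto\sqrt\sigma\,\mathbf 1_{[j/\sigma,(j+1)/\sigma)}$. Then (3) reads $F(m)=\det(I-B^+B^-)$, where
$$
B^\pm(u,v)=\sigma h_k^\pm,\qquad k=m+1+\lfloor\sigma u\rfloor+\lfloor\sigma v\rfloor .
$$
We have $|(k-f)/\sigma-(x+u+v)|\le2/\sigma$. So Lemma 9 and the bound on $\operatorname{Ai}'$ give
$$
|B^\pm(u,v)-\operatorname{Ai}(x+u+v)|\le\frac C\sigma\,\omega(x+u+v)\le\frac C\sigma\,\omega(x)\,e^{-(u+v)/2}.
$$
Thus $\|B^\pm-A_x\|_2\le C\omega(x)/\sigma$. Since also $\|A_x\|_2\le C\omega(x)$,
$$
\|B^+B^--A_x^2\|_1\le C\omega(x)^2/\sigma\le C\sigma^{-1/5}.
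$$
This is at most $1$ if $\sigma_*$ is large. Lemma 10 gives
$$
|F(m)-F_2(x)|\le C\sigma^{-1}\omega(x)^2e^{-\operatorname{Tr}A_x^2}\le Ce^{-|x|}/\sigma .
$$
For $x<0$ the last step uses $\operatorname{Tr}A_x^2\ge c|x|^{3/2}$.

*Case $x<-x_0$.* Let $m_1=\lfloor f-\sigma x_0\rfloor$ and $m_2=\lfloor f\rfloor$. Recall that $1/\sigma=e^{-5x_0}$. For large $\sigma_*$, the first case and (A) give $F(m_1)\le Ce^{-6x_0}$ and $F(m_2)\ge F_2(0)/2$. Also $m_2-m_1\le\sigma x_0+1$. Hence, for large $\sigma_*$, Lemma 7 applies with $\kappa=1/\sigma$, and
$$
F(m)\le Ce^{-6x_0}e^{-(|x|-x_0)}=Ce^{-|x|}/\sigma .
$$
Finally, $F_2(x)\le Ce^{-6|x|}\le Ce^{-|x|}/\sigma$. ∎

## 5. Tail bounds for every $\sigma$

**Proposition 12.** For all $t>0$ and $y\ge0$,
$$
\mathbb P(|\Lambda_t-f|\ge y)\le Ce^{-cy/(1+\sigma)} .
$$

*Proof.* For $\sigma\ge\sigma_*$ this follows from Proposition 11 and (A). Assume $\sigma<\sigma_*$.

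*Upper tail.* If $a=0$, then $f$ is the number of atoms, so $\Lambda_t\le f$. If $a>0$, use (4) with $R=2$ for $h^+_k$ and $R=\frac12$ for $h_k^-$. Lemma 8 and (6) show that $|e^{\pm\Phi}|\le C$ on the respective contours. Hence $|h_k^\pm|\le C2^{f-k}$ for $k\ge f+1$, and $\|\mathsf H_m^+\mathsf H_m^-\|_1\le C4^{f-m}$ for integers $m\ge f$. Therefore
$$
1-F(m)\le C4^{f-m}\qquad(m\ge f).\tag{7}
$$
This follows from (3) and Lemma 10 with $Q=0$ when the trace norm is at most $1$, and is trivial otherwise.

*A lower bound with positive probability.* Let $\mathcal J=\{i:q_i\ge\frac12\}$. We have $q_i(1+r_i)\le1$ for all $i$, and $q_i(1+r_i)\le8q_ir_i^2$ for $i\notin\mathcal J$. So (2) gives $|\mathcal J|\ge f-8\sigma^3$. We claim that
$$
\mathbb P(\Lambda_t\ge|\mathcal J|)\ge36^{-2}e^{-19\sigma^3}.\tag{8}
$$

We may assume $\mathcal J\neq\emptyset$. The atoms arrive according to independent Poisson processes of rates $p_i$. Wait for the atoms in $\mathcal J$ one after another, in increasing order. This takes time $\tau=\sum_{i\in\mathcal J}\xi_i/p_i$, where the $\xi_i$ are independent exponentials of mean $1$. If $\tau\le t$, then $\Lambda_t\ge|\mathcal J|$.

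Let $\mathbb Q$ be the law under which the $\xi_i$ are independent exponentials of means $q_i^2$. By (2), $\mathbb E_{\mathbb Q}\tau\le t$. Put $Z=\tau-\mathbb E_{\mathbb Q}\tau$ and $s^2=\mathbb E_{\mathbb Q}Z^2$. A centred sum of independent exponentials satisfies $\mathbb E_{\mathbb Q}Z^4\le9s^4$. The Hölder and Cauchy–Schwarz inequalities then give
$$
s/3\le\mathbb E_{\mathbb Q}|Z|=2\,\mathbb E_{\mathbb Q}\big[|Z|\mathbf 1_{Z\le0}\big]\le2s\,\mathbb Q(Z\le0)^{1/2}.
$$
Hence $\mathbb Q(\tau\le t)\ge1/36$.

For $i\in\mathcal J$, the number $y_i=(1-q_i^2)^2$ satisfies $y_i\le9/16$ and $y_i\le4r_i^2\le8q_ir_i^2$. A direct integration gives
$$
\mathbb E\Big[\Big(\frac{d\mathbb Q}{d\mathbb P}\Big)^2\Big]=\prod_{i\in\mathcal J}\frac1{1-y_i}\le\exp\Big(\frac{16}7\sum_{i\in\mathcal J}y_i\Big)\le e^{19\sigma^3}.
$$
By Cauchy–Schwarz, $\mathbb Q(\tau\le t)^2\le e^{19\sigma^3}\,\mathbb P(\tau\le t)$. This proves (8).

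*Lower tail.* Put $m_1=\lceil f-8\sigma_*^3\rceil-1$. By (8), $F(m_1)\le1-\delta$ for an absolute constant $\delta>0$. By (7), there is an integer $m_2\in[f,f+C]$ with $F(m_2)\ge1-\delta/2$. Since $0<m_2-m_1\le C$, Lemma 7 applies with an absolute constant $\kappa>0$. Thus $F(m)\le Ce^{-\kappa(f-m)}$ for all integers $m\le f$. ∎

## 6. Proof of Theorem 1

Write $f=f_n$ and $\sigma=\sigma_n$. Since $L_k$ is nondecreasing in $k$ and independent of $N_n$,
$$
\mathbb P(L_n\le z)\,\mathbb P(N_n\le n)\le\mathbb P(\Lambda_n\le z),\qquad\mathbb P(L_n\ge z)\,\mathbb P(N_n\ge n)\le\mathbb P(\Lambda_n\ge z).
$$
Both Poisson probabilities are bounded below by an absolute constant. So Proposition 12 gives
$$
\mathbb P(|L_n-f|\ge y)\le Ce^{-cy/(1+\sigma)}.
$$
The variable $f+\sigma\chi$ satisfies a bound of the same form. Hence the left side of (1) is at most $C\exp(-c|z-f|/(1+\sigma))$.

This proves (1) when $\sigma$ is below any given absolute constant. After halving $c$, it also proves (1) when $|z-f|\ge\sigma^{3/2}$. We may therefore assume that $\sigma\ge2\sigma_*$ and $z=f+\sigma x$ with $|x|\le\sqrt\sigma$. Put
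$$
\varepsilon=e^{-|x|}/\sigma .
$$
It suffices to show that $|\mathbb P(L_n\le z)-F_2(x)|\le C\varepsilon$.

**Step 1: nearby Poisson times.** Let $1\le\ell\le4\sigma$ and $|t-n|\le\ell\sqrt n$. Since $\sigma^3\le\sqrt n$, we have $t\ge n/2$. Lemma 6 gives
$$
|f_t-f|\le2\ell,\qquad|\sigma_t-\sigma|\le2\ell/\sigma^2 .
$$
Thus $\sigma_t\ge\sigma/2\ge\sigma_*$, and $x_t=(z-f_t)/\sigma_t$ satisfies $|x_t-x|\le C\ell/\sigma\le C$. Proposition 11 and the bound on $F_2'$ yield
$$
|\mathbb P(\Lambda_t\le z)-F_2(x)|\le C\ell\varepsilon.\tag{9}
$$

**Step 2: anti-concentration of the crossing time.** Let $T=\inf\{k:L_k>z\}$, which may be infinite. It is independent of $(N_t)$, and
$$
\{L_n\le z\}=\{n<T\},\qquad\{\Lambda_t\le z\}=\{N_t<T\}.
$$
For $1\le\ell\le\sigma$ put $t_\pm=n\pm4\ell\sqrt n$. By Chebyshev's inequality, with probability at least $7/9$ we have both $N_{t_-}<n-\ell\sqrt n$ and $N_{t_+}\ge n+\ell\sqrt n$. By independence and (9),
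$$
\tfrac79\,\mathbb P(|T-n|\le\ell\sqrt n)\le\mathbb P(N_{t_-}<T\le N_{t_+})=\mathbb P(\Lambda_{t_-}\le z)-\mathbb P(\Lambda_{t_+}\le z)\le C\ell\varepsilon.\tag{10}
$$

**Step 3: removing the Poissonization.** Let $\eta=1+|N_n-n|/\sqrt n$. It is independent of $T$, and the Poisson moment generating function gives $\mathbb Ee^\eta\le C$. If exactly one of the events $\{n<T\}$ and $\{N_n<T\}$ occurs, then $|T-n|\le\eta\sqrt n$. Conditioning on $\eta$ and using (10),
$$
|\mathbb P(L_n\le z)-\mathbb P(\Lambda_n\le z)|\le C\varepsilon\,\mathbb E\eta+\mathbb P(\eta>\sigma)\le C\varepsilon+Ce^{-\sigma}\le C\varepsilon .
$$
The last step uses $\varepsilon\ge e^{-\sqrt\sigma}/\sigma$. Together with (9) at $t=n$, $\ell=1$, this proves Theorem 1. ∎

## 7. Proofs of the corollaries

The law $\rho$ is again arbitrary.

**Proof of Corollary 2.** By (1) and (A),
$$
\mathbb P\big(|L_n-f_n|>y(1+\sigma_n)\big)\le Ce^{-cy}\qquad(y\ge0).\tag{11}
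$$
By Lemma 6, $f_n\to\infty$ and $0\le f_{n+1}-f_n\le1$. Let $n_j$ be the first $n$ with $f_n\ge j$, so that $j\le f_{n_j}\le j+1$ for large $j$. By (11) and Borel–Cantelli, almost surely
$$
|L_{n_j}-f_{n_j}|\le C(1+\sigma_{n_j})\log j\quad\text{for all large }j.
$$
For $n_j\le n\le n_{j+1}$ we have $L_{n_j}\le L_n\le L_{n_{j+1}}$. By Lemma 6, both $f_n$ and $\sigma_n^3$ vary by at most $2$ on this range. This gives the first claim. The others follow from $\sigma_n^3\le f_n/2$. ∎

**Proof of Corollary 3.**

(a) Integrate (1) against $dz$ and against $2|z-f_n|\,dz$. The first moments of $L_n-f_n$ and $\sigma_n\chi$ then differ by at most $C$, and their second moments by at most $C(1+\sigma_n)$. This gives both displayed bounds.

Since $f_n\ge1$ and $\sigma_n^3\le f_n/2$, it follows that $\operatorname{Var}L_n\le Cf_n^{2/3}$ and $\mathbb EL_n\ge\max(1,f_n-Cf_n^{1/3})\ge cf_n$.

(b) Suppose $\sigma_n\to\infty$. Convergence in law, convergence of moments and the upper bound on the distance follow from (1). On $[\lfloor f_n\rfloor,\lfloor f_n\rfloor+1)$ the distribution function of $L_n$ is constant, while that of $f_n+\sigma_n\chi$ increases by at least $c/\sigma_n$. This gives the lower bound.

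If $\sigma_n$ is bounded along a subsequence, then (11) shows that $\max_k\mathbb P(L_n=k)$ stays bounded away from $0$ along it. This rules out a continuous limit law.

(c) The claim is trivial for finite support, so let the support be infinite. By (a) and Lemma 6, $\operatorname{Var}L_n$ is bounded if and only if $\sup_{t\ge1}\sigma_t<\infty$. We have
$$
\sigma_t^3=\frac\gamma{a_t}+\sum_i\psi(p_i/a_t),\qquad\psi(u)=\frac u{(1+u)^3},\tag{12}
$$
and $a_t$ takes every value in $(0,a_1]$. The condition is necessary because $\psi\ge2/27$ on $[1,2]$. It is sufficient because $\psi(u)\le\min(u,u^{-2})$, which is summable over dyadic scales. ∎

**Proof of Corollary 4.** By Corollary 3(b), it is enough to check that $\sigma_n\to\infty$ and to verify the stated asymptotics. Write $a=a_n$, which tends to $0$.

(a) By dominated convergence, $a^2n=\mathbb E\big(\frac a{a+W}\big)^2\to\gamma$ and $a\sigma_n^3=\mathbb E\big(\frac a{a+W}\big)^3\to\gamma$. Hence $\sigma_n^3\sim\sqrt{\gamma n}$.

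(b) Here $\#\{i:a\le p_i<2a\}\to\infty$ as $a\to0$, so $\sigma_n\to\infty$ by (12).

(c) The identities (2) hold for every discrete law. Put $M=(b/a)^{1/\beta}$ and $J=\frac{\pi/\beta}{\sin(\pi/\beta)}$. For $u>0$ we have $q_{\lceil Mu\rceil}\to(1+u^\beta)^{-1}$, and $q_{\lceil Mu\rceil}=O(\min(1,u^{-\beta}))$ uniformly. Dominated convergence gives
$$
\frac1M\sum_iq_ir_i^{\,j}\to\int_0^\infty\frac{u^{j\beta}\,du}{(1+u^\beta)^{j+1}} .
$$
For $j=0,1,2$ this integral equals $J$, $J/\beta$ and $(\beta+1)J/(2\beta^2)$ respectively.

The first identity in (2) becomes $bnM^{-\beta}\sim MJ/\beta$, so $M\sim(\beta bn/J)^{1/(\beta+1)}$. The next two give $f_n\sim(\beta+1)MJ/\beta$ and $\sigma_n^3\sim f_n/(2\beta)$. Corollary 2 gives $L_n\sim f_n$. ∎

## 8. Proof of Proposition 5

For integers $0\le l<m$, let $Y$ be the length of the longest strictly increasing subsequence of $X_1,\dots,X_n$ that uses only values in $(l,m]$. We first show that
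$$
\mathbb P(L_n\ne l+Y)\le n\sum_{i>m}p_i+\frac{m-l+1}n\sum_{i\le l}\frac1{p_i}.\tag{13}
$$

If none of $X_1,\dots,X_n$ exceeds $m$, then $L_n\le l+Y$. This accounts for the first term.

For the other direction, let $\tau$ be the time needed to collect $1,\dots,l$ in order, so that $\mathbb E\tau=\sum_{i\le l}1/p_i$. Define $Y'\le Y$ like $Y$, but from $X_{\tau+1},\dots,X_n$. On $\{\tau\le n\}$ we have $L_n\ge l+Y'$.

A uniformly random set of $k$ of the $n$ positions retains, on average, a fraction $k/n$ of an optimal subsequence. With the strong Markov property, this gives $\mathbb E[Y'\mid\tau]\ge(1-\tau/n)\,\mathbb EY$. Hence
$$
\mathbb P(Y'\ne Y)\le\mathbb E(Y-Y')\le(m-l)\,\mathbb E\tau/n .
$$
Together with $\mathbb P(\tau>n)\le\mathbb E\tau/n$, this proves (13).

(a) Fix $d\ge1$, and take $l=k_n-d$ and $m=k_n+d$. As $n\to\infty$, the right side of (13) tends to a limit that is $O_{\theta,\lambda}(d\,\theta^d)$.

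Rescale time by $1/n$. The occurrences of the values $k_n+j$, $-d<j\le d$, converge to independent Poisson processes on $[0,1]$ with rates $\lambda\theta^j$. So $Y$ converges in law to the length $Y_d$ of the longest strictly increasing subsequence of the word formed by these processes. By (13), the laws of $Y_d-d$ form a Cauchy sequence in total variation, and $L_n-k_n$ converges to their limit.

(b) The definition of $k_n$ gives $k_n\to\infty$ and
$$
np_{k_n-1}\ge\sqrt{p_{k_n-1}/p_{k_n}}\to\infty,\qquad np_{k_n+1}\le\sqrt{p_{k_n+1}/p_{k_n}}\to0 .
$$
With $l=k_n-1$ and $m=k_n$, the right side of (13) therefore tends to $0$. In this case $Y$ is the indicator that the value $k_n$ occurs, and $\mathbb P(Y=0)=(1-p_{k_n})^n=e^{-np_{k_n}}+o(1)$. ∎
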